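\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Sm}{\mathfrak{S}_m}
\newcommand{\tR}{\widetilde{R}}
\newcommand{\tA}{\widetilde{A}}
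\newcommand{\tC}{\widetilde{C}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\sgn}{\mathrm{sgn}}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\val}{val}

\title{Components of affine Springer fibers\\ and isospectral Hilbert schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\gamma\in\mathfrak{gl}_n(\C[[t]])$ be any regular semisimple element, and let $\delta$ be the dimension of its affine Springer fiber in the affine Grassmannian. We prove that every irreducible component of this fiber is an arithmetically Gorenstein flat degeneration of the Segre variety $(\PP^1)^\delta$. In particular, its Hilbert function is $(k+1)^\delta$. We determine when the components are normal, which they always are for unramified $\gamma$, and show that they have rational singularities exactly when the spectral curve has only ADE singularities. The proofs realize a vector bundle over the component as the sign-isotypic part of a complete intersection in the product of Haiman's isospectral Hilbert scheme with an affine space.
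\end{abstract}

\tableofcontents

\section{Introduction}
This paper is about the singularities and projective geometry of affine Springer fibers for $GL_n$. Write $\cO=\C[[t]]$ and $\cK=\C((t))$. Let $\Gr_n$ be the affine Grassmannian of lattices in $\cK^n$, with its ample determinant bundle $\cO(1)$. For $\gamma\in\mathfrak{gl}_n(\cO)$ regular semisimple over $\cK$, the affine Springer fiber is
$$\Sp_\gamma=\{L\in\Gr_n\mid \gamma L\subseteq L\}.$$
Both $\Sp_\gamma$ and its irreducible components carry the reduced scheme structure.

When $n=2$, the components are Schubert varieties. They are therefore normal and Cohen--Macaulay \cite{Fal}, and the sections of $\cO(k)$ are dual to Demazure modules of known dimension \cite{FL}. For larger $n$ the components vary with $\gamma$ and are in general not Schubert varieties. They include the Jacobi factors of all plane branches \cite{Rego,PS}, and are closely related to the fundamental domains of \cite{Chen}. We know of no earlier result giving the Cohen--Macaulay property or the Hilbert function in this generality.

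Our main result, proved as Theorems \ref{thm:gor} and \ref{thm:hilb}, needs no hypothesis on the ramification or root valuations of $\gamma$.

\begin{theorem}\label{thm:main}
Let $F$ be an irreducible component of $\Sp_\gamma$, and suppose $\delta=\dim\Sp_\gamma$ is positive.
\begin{enumerate}
\item $F$ is Gorenstein, and $\omega_F\cong\cO_F(-2)$.
\item For $k\geq-1$, we have $H^i(F,\cO(k))=0$ for $i>0$ and
$$\dim H^0(F,\cO(k))=(k+1)^\delta.$$
\item The ring $\bigoplus_{k\geq0}H^0(F,\cO(k))$ is Gorenstein and is generated by the Pl\"ucker coordinates.
\item The resulting subvariety $F\subset\PP^{2^\delta-1}$ is a flat limit of Segre varieties $(\PP^1)^\delta$. In particular, it has degree $\delta!$.
\end{enumerate}
\end{theorem}

\subsection{Singularities}
The analogy with Schubert varieties does not extend to normality or rational singularities. Both properties can be read off from the spectral curve $C_\gamma=\{\det(y-\gamma(t))=0\}$.

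\begin{theorem}\label{thm:sing}
Let $F$ be an irreducible component of $\Sp_\gamma$.
\begin{enumerate}
\item $F$ is normal if and only if each singular point of $C_\gamma$ has at most one singular branch, and every branch has multiplicity at most three.
\item $F$ has rational singularities if and only if all singularities of $C_\gamma$ are of type ADE.
\end{enumerate}
\end{theorem}

\subsection{The unramified case}
If $\gamma$ is diagonal, the diagonal torus $T$ acts on $F$, and Theorem \ref{thm:main} refines to a character formula.

\begin{theorem}\label{thm:unram}
Let $\gamma=\mathrm{diag}(\gamma_1,\ldots,\gamma_n)$ and $d_{ij}=\val(\gamma_i-\gamma_j)$. Then every component $F$ of $\Sp_\gamma$ is normal. For a suitable $T$-linearization of $\cO(1)$,
$$\operatorname{ch}_T H^0(F,\cO(k))=\prod_{i<j}\left(\frac{x_i^{k+1}-x_j^{k+1}}{x_i-x_j}\right)^{d_{ij}}\qquad(k\geq 0).$$
If $\gamma=tz$ with $z$ a regular diagonal matrix over $\C$, then $F$ is also a flat limit of the variety of complete flags in $\C^n$.
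\end{theorem}

For $\gamma=t^dz$, the right-hand side is the character of $V_{k\rho}^{\otimes d}$, where $\rho=(n-1,\ldots,1,0)$. The last assertion shows that the flag variety and $(\PP^1)^{\binom n2}$ have a common normal Gorenstein degeneration. For $n=3$, a degeneration of this kind is familiar from the cone over the del Pezzo surface of degree six \cite{Alt}.

\subsection{Relation to Hilbert schemes of points}
Kivinen \cite{Kiv} identified the equivariant Borel--Moore homology of $\Sp_{t^dz}$ with the sections of $\cO(d)$ on the isospectral Hilbert scheme of $\C^*\times\C$. We show that isospectral Hilbert schemes also govern the local rings of the components, for arbitrary $\gamma$.

Given a parametrized plane curve, we pull back the isospectral Hilbert scheme $X_m$ along the parametrization and take the sign-isotypic part of the structure sheaf. This construction, and the fact that Haiman's theorem \cite{Hai01} makes the resulting sheaf Cohen--Macaulay, are due to Arinkin \cite[Section 4]{Ari}. He used them to construct the Poincar\'e sheaf of a compactified Jacobian.

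We add two observations. First, for the normalization of the curve this sheaf is generated by the Vandermonde determinant, and it is the structure sheaf of an explicit blow-up of affine space. Second, when $m$ is twice the $\delta$-invariant, the blow-up is a vector bundle over a component of the affine Springer fiber. The cohomology of the component is then a direct summand of the cohomology of the blow-up, as in Kempf's method of collapsing \cite{Kem}, and Haiman's vanishing theorem \cite{Hai02} applies. We compute the Hilbert function by a $\delta$-constant deformation to a nodal curve. Such deformations were brought into affine Springer theory by Laumon \cite{Lau}.

There is also a consequence for projective curves, proved in Section \ref{sec:jac}.

\begin{corollary}\label{cor:jac}
The compactified Jacobian of an integral projective curve with planar singularities has a canonical finite birational Gorenstein model. If all local branches of the curve are smooth, this model is the normalization.
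\end{corollary}

For nodal curves, this model is the classical presentation scheme \cite{AK}, whose relation to the Poincar\'e sheaf is studied in \cite{FHHO}.

\subsection{Organization}
Section \ref{sec:asf} describes the components and the blow-up attached to them. Section \ref{sec:iso} relates this blow-up to the isospectral Hilbert scheme. We prove Theorem \ref{thm:main} in Section \ref{sec:coh} and Theorem \ref{thm:sing} in Section \ref{sec:sing}. Section \ref{sec:app} treats unramified elements and compactified Jacobians.

\section{Affine Springer fibers}\label{sec:asf}
\subsection{Definitions}
Call $R$ a \emph{planar ring} if it is a finite product of reduced one-dimensional rings $\C[[x,y]]/(f)$. Let $E$ be its total ring of fractions, $\tR$ its normalization and $\fc$ its conductor. Put
$$\delta=\dim\tR/R,\qquad V=\tR/\fc,\qquad W=R/\fc.$$
We call $(V,W)$ the \emph{conductor pair} of $R$.

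Since $R$ is Gorenstein, $\dim V=2\delta$ and $\dim W=\delta$. Moreover, there is a linear form $\ell$ on $V$ such that the pairing $\ell(uv)$ is nondegenerate and $W^\perp=W$. One takes for $\ell(u)$ the sum of the residues of $u\eta$, where $\eta$ generates the dualizing module \cite[Chapter IV]{Ser}. We identify an $R$-module between $\fc$ and $\tR$ with its image in $V$.

\begin{definition}
Let $F_R$ be the reduced closure of the orbit $\{uW\mid u\in V^\times\}$ in the Grassmannian $\Gr(\delta,V)$. Let $\cO(1)$ be the Pl\"ucker bundle, with fiber $\det(V/M)$ at $M$.
\end{definition}

The orbit is $V^\times/W^\times$, so $F_R$ is a rational variety of dimension $\delta$. All its points are $W$-submodules of $V$. We have $F_{R\times R'}=F_R\times F_{R'}$, compatibly with $\cO(1)$.

For $\gamma$ as in the introduction, $R=\cO[\gamma]$ is a planar ring, and $\cK^n$ is a free $E$-module of rank one. This identifies $\Sp_\gamma$ with the set of fractional ideals of $R$. The principal ones are dense; see \cite{AIK,Rego} and \cite[\S4.16]{Ngo}. Hence the irreducible components of $\Sp_\gamma$ are the translates $uF_R$ with $u\in E^\times$. On each of them the determinant bundle is isomorphic to the Pl\"ucker bundle. It therefore suffices to study $F_R$.

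\begin{example}\label{ex:node}
For a node, $V=\C\times\C$ and $W$ is the diagonal, so $F_R=\PP^1$. For a product of $\delta$ nodes, $F_R$ is $(\PP^1)^\delta$ in its Segre embedding.
\end{example}

\subsection{A determinantal blow-up}
For $v\in V$, let $\phi_v:V\to V/W$ be the map $u\mapsto vu$. Let $I_R\subset\C[V]$ be the ideal of $\delta\times\delta$ minors of $\phi_v$. It is generated by forms of degree $\delta$, and it is invariant under multiplication by $V^\times$. Let $\sigma:Y_R\to V$ be the blow-up of $I_R$, and put $\cO_{Y_R}(1)=I_R\cO_{Y_R}$.

\begin{lemma}\label{lem:bundle}
We have
$$Y_R=\{(v,M)\in V\times F_R\mid vM\subseteq W\}.$$
The projection $\pi:Y_R\to F_R$ is a vector bundle of rank $\delta$ with determinant $\cO(-1)$, and $\cO_{Y_R}(1)=\pi^*\cO(1)$.
\end{lemma}
\begin{proof}
If $v$ is a unit, then $\phi_v$ is surjective with kernel $v^{-1}W$, and its minors are the Pl\"ucker coordinates of this kernel. So $Y_R$ is the closure of the graph of $v\mapsto v^{-1}W$, and $\cO_{Y_R}(1)$ is pulled back from $F_R$.

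For a $W$-submodule $M$, the condition $vM\subseteq W=W^\perp$ is equivalent to $v\in M^\perp$. The spaces $M^\perp\cong(V/M)^*$ form a vector bundle on $F_R$ with determinant $\cO(-1)$. Its total space is integral and closed in $V\times F_R$. The nonempty open subset where $v$ is a unit is exactly the graph above.
\end{proof}

\subsection{Polynomial curves}\label{sec:poly}
Fix coprime integers $a,b\geq2$ and put $g=(a-1)(b-1)/2$. Let $\Sigma$ be the affine space of pairs $\nu=(x(s),y(s))$ of monic polynomials of degrees $a$ and $b$. Each $\nu:\C\to\C^2$ is finite. It is birational onto its image $C_\nu$, because its degree divides both $a$ and $b$.

Let $S$ be either $\Sigma$ or a single point of $\Sigma$, and set
$$B=\C[S],\qquad \tA=B[s],\qquad A=B[x(s),y(s)]\subset\tA.$$

\begin{lemma}\label{lem:cond}
The $B$-module $\tA/A$ is free of rank $g$. The conductor of $A\subset\tA$ is generated by a monic polynomial $c$ of degree $2g$. Both commute with specialization to points of $S$.
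\end{lemma}
\begin{proof}
The ring $\tA$ is free of rank $a$ over $B[x]$. Let $f$ be the characteristic polynomial of $y$. By Cayley--Hamilton, $A$ is spanned by the $x^iy^j$ with $j<a$. These are monic of distinct degrees, and their degrees run through the semigroup generated by $a$ and $b$. That semigroup has $g$ gaps, which proves the first claim.

By Euler's formula, the duals of $A$ and $\tA$ under the trace form over $B[x]$ are $f_y^{-1}A$ and $x'(s)^{-1}\tA$. So the conductor is generated by $f_y/x'(s)$, both over $S$ and at each point. Every specialization of this polynomial has degree $2g$, because $C_\nu$ is Gorenstein. Its leading coefficient is therefore a unit.
\end{proof}

Thus $\cV=\tA/c\tA$ and $\cW=A/c\tA$ form a flat family of pairs of algebras. The fiber at $\nu$ is the product of the conductor pairs of the singularities of $C_\nu$.

\begin{lemma}\label{lem:model}
\begin{enumerate}
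\item Every planar ring $R$ is the product of some completed local rings of $C_\nu$, for suitable $a$, $b$ and $\nu$.
\item For general $\nu\in\Sigma$, the curve $C_\nu$ is nodal.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Present $R$ as a quotient of the completion of $\C[x,y]$ at distinct points $(0,\lambda_i)$. Let $x_0,y_0\in R$ be the images of the coordinates. Identify $\tR$ with the completion of $\C[s]$ at points $p_1,\ldots,p_r$. The square of the Jacobson radical of $R$ contains an ideal $\mathfrak n$ of $\tR$ of finite colength.

By the Chinese remainder theorem, there are monic polynomials $x\equiv x_0$ and $y\equiv y_0$ modulo $\mathfrak n$, of large coprime degrees. We can also require that $y$ avoids the values $\lambda_i$ at the zeros of $x$ other than the $p_j$. Then $x$ and $y$ generate $R$ topologically, and the $p_j$ are the only preimages of the points $(0,\lambda_i)$.

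(2) A planar singularity is a node exactly when its algebra $V$ is reduced, since $W$ is then a field and $\delta=1$. So being nodal is the open condition that $c$ has simple roots. It holds for the pair $(T_a,T_b)$ of monic Chebyshev polynomials. Indeed, the image is the curve $T_b(x)=T_a(y)$, and the critical points of $T_a$ and $T_b$ are nondegenerate.
\end{proof}

\section{The isospectral Hilbert scheme}\label{sec:iso}
\subsection{Definitions}
Let $P=\C[x_1,y_1,\ldots,x_m,y_m]$. Let $\mathsf A\subset P$ be the space of alternating polynomials for the diagonal action of $\Sm$, and let $J=\mathsf AP$. The isospectral Hilbert scheme is the reduced fiber product
$$X_m=\left(\Hilb^m(\C^2)\times_{\C^{2m}/\Sm}\C^{2m}\right)^{\mathrm{red}}.$$
We use the following results of Haiman.

\begin{theorem}[{\cite[Section 3]{Hai01}, \cite[Theorem 2.1]{Hai02}}]\label{thm:haiman}
\leavevmode
\begin{enumerate}
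\item $\Hilb^m(\C^2)=\Proj\bigoplus_{k\ge0}\mathsf A^k$, where $\mathsf A^0=P^{\Sm}$. The scheme $X_m$ is the blow-up of $J$, and $\cO(1)$ pulls back to $J\cO_{X_m}$.
\item $X_m$ is normal and Gorenstein.
\item For $k\geq0$, we have $H^0(X_m,\cO(k))=J^k$ and $H^i(X_m,\cO(k))=0$ for $i>0$.
\end{enumerate}
\end{theorem}

We also use Brian\c con's theorem \cite{Bri}. The punctual Hilbert scheme of length $m$ is irreducible of dimension $m-1$, and its general point is curvilinear, meaning that it lies on a smooth curve. Consequently, the fiber of $X_m\to\C^{2m}$ over a tuple with $l$ distinct entries has dimension $m-l$.

For $\alpha\in\mathsf A$, write $[\alpha]$ for the corresponding section of $\cO(1)$. We give $\cO(1)$ on $X_m$ the $\Sm$-action pulled back from the Hilbert scheme. Then each $[\alpha]$ is invariant, and $J\cO_{X_m}\cong\cO(1)\otimes\sgn$. Outside a subset of codimension two, $X_m$ is the blow-up of a smooth center of codimension two. The volume form of $\C^{2m}$ is invariant, so part (2) gives an equivariant isomorphism
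\begin{equation}\label{eq:omegaX}
\omega_{X_m}\cong(J\cO_{X_m})^{-1}\cong\cO(-1)\otimes\sgn.
\end{equation}

\subsection{Restriction to a parametrized curve}
Keep the notation of Section \ref{sec:poly}. Let $Q=B[s_1,\ldots,s_m]$ and $\Delta=\prod_{i<j}(s_j-s_i)$. The scheme $D_m=\Spec Q^{\Sm}$ parametrizes monic polynomials $q=\prod_i(s-s_i)$ over $S$.

Map $P$ to $Q$ by $x_i\mapsto x(s_i)$ and $y_i\mapsto y(s_i)$. The image of $\alpha\in\mathsf A$ is $\bar\alpha\Delta$ for a unique $\bar\alpha\in Q^{\Sm}$. Let $I_m$ be the ideal generated by the $\bar\alpha$. Let $Y_m\to D_m$ be its blow-up, with $\cO(1)=I_m\cO_{Y_m}$.

The ideal $I_m$ is generated by the elements $\det(f_i(s_j))/\Delta$ with $f_1,\ldots,f_m\in A$. These are the maximal minors of $A\to\tA/q\tA$ in the basis $1,s,\ldots,s^{m-1}$. Therefore
\begin{equation}\label{eq:fitting}
I_m\text{ is the zeroth Fitting ideal of the family }\tA/(A+q\tA)=\operatorname{coker}\big(\cV\xrightarrow{\,q\,}\cV/\cW\big).
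\end{equation}
In particular, $I_m$ is the unit ideal wherever $q$ is prime to $c$.

\begin{theorem}\label{thm:key}
The variety $Y_m$ is a closed subscheme of $\Hilb^m(\C^2)\times D_m$, and:
\begin{enumerate}
\item $Y_m$ is Gorenstein with $\omega_{Y_m}\cong\cO(-1)$.
\item For $k\geq0$, we have $H^0(Y_m,\cO(k))=I_m^k$ and $H^i(Y_m,\cO(k))=0$ for $i>0$.
\item For $S=\Sigma$, the ideal $I_m^k$ is flat over $\Sigma$. Its fiber at $\nu$ maps isomorphically onto the corresponding ideal for $S=\{\nu\}$.
\end{enumerate}
\end{theorem}
\begin{proof}
\emph{Step 1: a complete intersection.}
Let $Z\subset X_m\times\Spec Q$ be the subscheme defined by the $2m$ equations
$$x_i=x(s_i),\qquad y_i=y(s_i).$$
Fix $\nu\in S$. Since $\nu$ is finite, the tuples $(s_i)$ with exactly $l$ distinct images form a set of dimension $l$. The part of $Z_\nu$ above this set has dimension $l+(m-l)=m$. So $Z$ has codimension $2m$, and the equations form a regular sequence along $Z$.

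It follows that $Z$ is Gorenstein of pure dimension $m+\dim S$. It is flat over $S$, because $S$ is smooth and all fibers have dimension $m$. The same count gives a second fact:
\begin{equation}\label{eq:small}
\text{the locus in $Z$ where some $s_i$ is a root of $c$ has dimension less than $\dim Z$.}
\end{equation}
Indeed, one of the $l$ image points is then confined to a finite set.

The group $\Sm$ permutes the equations in pairs, so it acts trivially on their wedge product. It acts on $ds_1\wedge\cdots\wedge ds_m$ by $\sgn$. By adjunction and \eqref{eq:omegaX}, we have an equivariant isomorphism
\begin{equation}\label{eq:omegaZ}
\omega_Z\cong\cO(-1).
\end{equation}

\emph{Step 2: the sign part.}
Put $\mathbb H=\Hilb^m(\C^2)\times D_m$, and let $\psi:Z\to\mathbb H$ be the projection. Since $X_m$ is closed in $\Hilb^m(\C^2)\times\C^{2m}$, the scheme $Z$ is closed in $\Hilb^m(\C^2)\times\Spec Q$. Hence $\psi$ is finite, and $(\psi_*\cO_Z)^{\sgn}$ is a quotient of
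$$\cO_{\Hilb}\otimes Q^{\sgn}=\Delta\cdot\cO_{\mathbb H}.$$
So there is a closed subscheme $Y\subset\mathbb H$ for which multiplication by $\Delta$ is an isomorphism
$$\cO_Y\xrightarrow{\ \sim\ }(\psi_*\cO_Z)^{\sgn}.$$
The scheme $Y$ is nonempty, since $\Delta$ is nonzero at tuples with distinct images. As $\cO_Y$ is a direct summand of $\psi_*\cO_Z$, it is Cohen--Macaulay of pure dimension $\dim D_m$. For the same reason it is flat over $S$, and its formation commutes with specialization.

Duality for the finite map $\psi$ gives $\psi_*\omega_Z=\mathcal{E}xt^{2m}(\psi_*\cO_Z,\omega_{\mathbb H})$. Taking sign parts and using \eqref{eq:omegaZ}, we get $\omega_Y\cong\cO_Y(-1)$.

\emph{Step 3: $Y$ is the blow-up.}
The scheme $Y$ lies in the fiber product of $\Hilb^m(\C^2)$ and $D_m$ over $\C^{2m}/\Sm$. By Theorem \ref{thm:haiman}(1), finitely many of the sections $[\alpha]$ embed it in a projective space over $D_m$.

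On $X_m$ we have $\alpha[\beta]=\beta[\alpha]$ for $\alpha,\beta\in\mathsf A$. Hence $\Delta(\bar\alpha[\beta]-\bar\beta[\alpha])=0$ on $Z$, which means that
$$\bar\alpha[\beta]=\bar\beta[\alpha]\quad\text{on }Y.$$
Let $U\subset D_m$ be the open set where $q$ is prime to $c$. The $\bar\alpha$ generate the unit ideal on $U$. So $Y|_U$ is a closed subscheme of the graph of the map they define. By \eqref{eq:small}, $Y|_U$ is dense in $Y$, so it has dimension $\dim U$ and equals the graph. Since $Y$ has no embedded components, it is the reduced closure of the graph. Thus $Y=Y_m$, with $[\alpha]$ corresponding to $\bar\alpha$. This proves (1).

\emph{Step 4: cohomology.}
Resolve $\cO_Z(k)$ by the Koszul complex on $X_m\times\Spec Q$. Its terms are direct sums of copies of $\cO(k)$. By Theorem \ref{thm:haiman}(3), $H^i(Z,\cO(k))=0$ for $i>0$, and $J^k\otimes_\C Q$ surjects onto $H^0(Z,\cO(k))$.

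Since $J^k=\mathsf A^kP$, the module $H^0(Z,\cO(k))$ is spanned over $Q$ by the invariant sections $[\alpha_1]\cdots[\alpha_k]$. Its sign part is therefore spanned over $Q^{\Sm}$ by the sections $\Delta[\alpha_1]\cdots[\alpha_k]$. This proves (2).

Finally, a finite \v Cech complex for $\cO_Y(k)$ consists of flat $B$-modules and has cohomology only in degree zero. That cohomology is therefore flat and commutes with base change. This proves (3).
\end{proof}

\begin{remark}
Near a polynomial $q$ with distinct roots, $\Sm$ acts freely and $Y_m$ is \'etale locally isomorphic to $Z$. If $\nu$ is an immersion at these roots, the $s_i$ can be eliminated. Then $Y_m$ is locally cut out of $X_m$ itself by $m$ equations, which say that the $i$th point lies on a given smooth branch.
\end{remark}

\section{Line bundles on the components}\label{sec:coh}
\subsection{Cohomology}
Take $m=2g$ and write $q=c+v$ with $\deg v<2g$. This identifies $D_{2g}$ with the total space of $\cV$. By \eqref{eq:fitting},
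\begin{equation}\label{eq:2g}
I_{2g}\text{ is the ideal of maximal minors of }\phi_v:\cV\to\cV/\cW.
\end{equation}

\begin{proposition}\label{prop:YR}
For every planar ring $R$, the variety $Y_R$ is Gorenstein with $\omega_{Y_R}\cong\cO(-1)$. We have $H^0(Y_R,\cO(k))=I_R^k$ for $k\geq0$, and $H^i(Y_R,\cO(k))=0$ for $i>0$ and $k\geq-1$.
\end{proposition}
\begin{proof}
Choose $\nu$ as in Lemma \ref{lem:model}(1). The fiber of $(\cV,\cW)$ at $\nu$ is $(V\times V',W\times W')$, where $(V',W')$ comes from the remaining singularities. On the affine open set $V\times V'^\times$, the ideal $I_{2g}$ is generated by $I_R$. So over this set $Y_{2g}$ is $Y_R\times V'^\times$. Theorem \ref{thm:key} now gives everything except the case $k=-1$.

For that case, note that $\mathbf R\sigma_*\cO_{Y_R}=\cO_V$. Grothendieck duality gives $\mathbf R\sigma_*\omega_{Y_R}=\omega_V$.
\end{proof}

Write $(I_R^k)_{k\delta}$ for the homogeneous part of $I_R^k$ of degree $k\delta$. It is spanned by the products of $k$ minors.

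\begin{theorem}\label{thm:gor}
Suppose $\delta>0$. Then $F_R$ is Gorenstein with $\omega_{F_R}\cong\cO(-2)$. For $k\geq-1$ the bundle $\cO(k)$ has no higher cohomology. For $k\geq 0$,
$$H^0(F_R,\cO(k))\cong(I_R^k)_{k\delta}.$$
The section ring of $\cO(1)$ is Gorenstein and is generated by the Pl\"ucker coordinates.
\end{theorem}
\begin{proof}
By Lemma \ref{lem:bundle}, $Y_R$ is a vector bundle over $F_R$. So $F_R$ is Gorenstein and $\omega_{Y_R}=\pi^*(\omega_{F_R}(1))$. Restricting to the zero section gives $\omega_{F_R}\cong\cO(-2)$. The sheaf $\cO(k)$ is a direct summand of $\pi_*\cO_{Y_R}(k)$, which gives the vanishing.

Restriction to the zero section maps $H^0(Y_R,\cO(k))=I_R^k$ onto $H^0(F_R,\cO(k))$ and kills all multiples of linear forms on $V$. So $H^0(F_R,\cO(k))$ is spanned by monomials in the Pl\"ucker coordinates. The injective map $\pi^*$ takes these to the products of minors.

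We have $H^0(F_R,\cO(k))=0$ for $k<0$, since $F_R$ is integral of positive dimension. By Serre duality, $\cO(k)$ has cohomology only in degree $\delta$ when $k\leq-2$. Hence $H^i(F_R,\cO(k))=0$ for $0<i<\delta$ and all $k$, and the section ring is Cohen--Macaulay. Its canonical module is $\bigoplus_kH^0(F_R,\cO(k-2))$, which is free of rank one.
\end{proof}

\subsection{The Hilbert function}
\begin{theorem}\label{thm:hilb}
For every planar ring $R$ and $k\geq0$, we have $\dim H^0(F_R,\cO(k))=(k+1)^\delta$. There is a flat family of subschemes of $\PP^{2^\delta-1}$ over a smooth curve whose special fiber is $F_R$ and whose general fiber is a Segre variety $(\PP^1)^\delta$.
\end{theorem}
\begin{proof}
Put $\chi_R(k)=\dim(I_R^k)_{k\delta}$. This function is multiplicative under products of planar rings. By Example \ref{ex:node}, it equals $(k+1)^\delta$ for a product of nodes.

First consider the product of all singularities of $C_\nu$. By \eqref{eq:2g}, the ideal $I_{2g}^k$ over $\Sigma$ is graded by degree in $v$. By Theorem \ref{thm:key}(3), its part of degree $kg$ is a vector bundle on $\Sigma$, whose fiber at $\nu$ is the space that defines $\chi(k)$ for $C_\nu$. By Lemma \ref{lem:model}(2), its rank is $(k+1)^g$.

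Now choose $\nu$ for $R$ as in Lemma \ref{lem:model}(1), and let $R'$ be the product of the remaining singularities. We have shown that
\begin{equation}\label{eq:product}
\chi_R(k)\chi_{R'}(k)=(k+1)^g.
\end{equation}
Take a line in $\Sigma$ through $\nu$ whose general member is nodal. The idempotent of $\cW_\nu$ that cuts out $W$ lifts to an idempotent $e$ of $\cW$ over a connected \'etale neighborhood $S'$ of $\nu$ in this line. The family $(e\cV,e\cW)$ has special fiber $(V,W)$. Its general fiber is the conductor pair of $\delta$ nodes.

After shrinking $S'$, trivialize $\det(e\cV/e\cW)$. Taking products of minors then defines a map of vector bundles
\begin{equation}\label{eq:rank}
\Sym^k\Lambda^\delta(e\cV)\longrightarrow\Sym^{k\delta}(e\cV)^*.
\end{equation}
Its rank at each point is the value of $\chi(k)$ for that fiber. By semicontinuity, $\chi_R(k)\leq(k+1)^\delta$. In the same way, $\chi_{R'}(k)\leq(k+1)^{g-\delta}$. By \eqref{eq:product}, both are equalities.

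This holds for every planar ring, so the maps \eqref{eq:rank} have constant rank. Their images form a flat graded algebra over $S'$ that commutes with specialization. By Theorem \ref{thm:gor}, its $\Proj$ is the required family.
\end{proof}

\begin{example}
Let $R=\C[[s^a,s^b]]$, and let $w_1<\cdots<w_\delta$ be the elements of its value semigroup below $2\delta$. Identify $\Lambda^\delta V$ with the span of the Schur functions in a $\delta\times\delta$ box, so that the derivation $s^j$ acts by skewing with the $j$th power sum. The point $W$ corresponds to the partition $\kappa$ with $\kappa_i=\delta+i-1-w_i$. The case $k=1$ of the theorem says that the skew Schur functions of shapes $\kappa/\lambda$ span a space of dimension $2^\delta$. For $(a,b)=(3,4)$ we get $\kappa=(3,1,1)$, and the graded dimensions are $1,1,2,2,1,1$.
\end{example}

\section{Singularities of the components}\label{sec:sing}
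We now prove Theorem \ref{thm:sing}. Since $F_R$ is a product over the local factors of $R$, we may assume that $R$ is local. Realize it at a point $p$ of a curve $C_\nu$, and take $S=\{\nu\}$. Let $p_1,\ldots,p_r$ be the preimages of $p$, and let $\mu_j$ be the multiplicity of the branch at $p_j$.

\subsection{Local models}
Let $\tC\subset\C$ be the complement of the preimages of the other singular points. Let $D_m^\circ\subset D_m$ be the set of polynomials with all roots in $\tC$, and let $Y_m^\circ$ be its preimage in $Y_m$.

\begin{lemma}\label{lem:smooth}
The map $D_m^\circ\times V^\times\to V$, $(q,u)\mapsto qu$, is smooth, and the pullback of $Y_R$ along it is $Y_m^\circ\times V^\times$. Consequently $F_R$ is normal, or has rational singularities, if and only if all $Y_m^\circ$ have the same property.
\end{lemma}
\begin{proof}
The differential is surjective because polynomials of degree less than $m$ span $V/qV$. By \eqref{eq:fitting} and $V^\times$-invariance, $I_R$ pulls back to $I_m$. Blowing up commutes with flat base change. We get smooth maps $Y_m^\circ\times V^\times\to Y_R\to F_R$. For $m=2\delta$ the composite is surjective, since some $q\in D^\circ_m$ maps to $0\in V$.
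\end{proof}

Next we find equations near a curvilinear subscheme. Let $x,y$ now be any analytic coordinates centered at $p$. Let $H_N$ be the space of polynomials in one variable of degree less than $N$. Take $h_0\in H_N$ with $h_0(0)=0$, and suppose that $y-h_0(x)$ has finite order $o_j$ at each $p_j$. For integers $l_j\geq0$ with $m=\sum_jl_j\leq N$, put
$$q_0=\prod_j(s-p_j)^{l_j},\qquad \xi_0=\{x^m=y-h_0(x)=0\}.$$

\begin{lemma}\label{lem:chart}
The pair $(\xi_0,q_0)$ lies in $Y_m$ if and only if $l_j\leq o_j$ for all $j$. In that case, the product of the germ of $Y_m$ at this point with $\C^{N-m}$ is isomorphic to the germ at $(h_0,q_0)$ of
$$\cD=\{(h,q)\in H_N\times D_m\mid q\text{ divides }y(s)-h(x(s))\text{ near the points }p_j\}.$$
\end{lemma}
\begin{proof}
Subschemes near $\xi_0$ have ideals $(f(x),y-h_1(x))$, with $f$ monic of degree $m$ and $\deg h_1<m$. The coefficients of $f$ and $h_1$ are coordinates on the Hilbert scheme. On $Y_m$, the polynomial $f$ is determined by $q$: its roots are the $x(s_i)$.

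Writing $h=h_1+fh_2$, we embed $Y_m\times\C^{N-m}$ locally in $H_N\times D_m$. The image is the closure of the set of $(h,q)$ for which the roots of $q$ map to $m$ distinct points on the graph of $h$. This closure lies in $\cD$.

Conversely, $\cD$ is defined by $m$ equations and is quasi-finite over $H_N$. So it is a complete intersection of dimension $N$, and each of its components dominates $H_N$. By varying the constant term of $h$, we see that for general $h$ the zeros of $y-h(x)$ near the $p_j$ are simple and different from the $p_j$. Hence $\cD$ is reduced, and its general points lie in the set above.
\end{proof}

\subsection{Normality}
The following is a restatement of Theorem \ref{thm:sing}(1).

\begin{proposition}\label{prop:normal}
$F_R$ is normal if and only if $\sum_j\lfloor\mu_j/2\rfloor\leq1$.
\end{proposition}
\begin{proof}
Consider a point $(\xi_0,q_0)\in Y_m$ as in Lemma \ref{lem:chart}, with $N=m\geq2$ and $h_0'(0)$ general. Then $o_j=\mu_j$. Write $y-h_0(x)=q_0q_0^*$ in $\tR$. Up to sign, the differential of the equations of $\cD$ is
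$$(\dot h,\dot q)\longmapsto\dot h(x)+q_0^*\dot q\in\tR/(q_0).$$
The cokernel of the second term is $\tR/(q_0,q_0^*)$. It has dimension $\sum_j\min(l_j,\mu_j-l_j)$. The function $x$ vanishes in this algebra, so the first term contributes only the constants. Therefore
\begin{equation}\label{eq:jacobian}
Y_m\text{ is smooth at }(\xi_0,q_0)\iff\sum_j\min(l_j,\mu_j-l_j)\leq1.
\end{equation}

Suppose $\sum_j\lfloor\mu_j/2\rfloor\geq2$, and take $l_j=\lfloor\mu_j/2\rfloor$. Varying $h_0$ gives a family of singular points of dimension $m-1$. So $Y_m^\circ$ is not normal, and neither is $F_R$.

Suppose instead that $\sum_j\lfloor\mu_j/2\rfloor\leq1$. Since $Y_m^\circ$ is Cohen--Macaulay, it suffices to show that it is smooth in codimension one. We use induction on $m$, starting from $Y_1^\circ=\tC$. A factor of $q$ with no roots among the $p_j$ is a unit in $V$. So if $q$ has a root different from all $p_j$, then near $q$ the variety $Y_m^\circ$ is \'etale locally the product of a smooth variety with some $Y_{m'}^\circ$, $m'<m$.

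It remains to consider a prime divisor lying over one of the finitely many polynomials $q_0$. It embeds in the punctual Hilbert scheme at $p$. By Brian\c con's theorem it is the whole punctual Hilbert scheme. Its general point is then smooth by \eqref{eq:jacobian}.
\end{proof}

\subsection{Rational singularities}
A normal Cohen--Macaulay variety $Y$ has rational singularities if and only if $\tau_*\omega_{\widehat Y}=\omega_Y$ for a resolution $\tau:\widehat Y\to Y$, or equivalently for every resolution \cite[\S5.1]{KM}.

The ADE curve singularities are the double points, together with the triple points whose strict transform under one blow-up has no triple point \cite[\S II.8]{BHPV}. For a triple point of this kind, one of the following holds:
\begin{itemize}
\item there are three smooth branches, not all tangent;
\item there are two branches, one of them smooth, with intersection number $2$ or $3$;
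\item there is one branch, which is $(s^3,s^4)$ or $(s^3,s^5)$ in suitable coordinates.
\end{itemize}

The next two propositions prove Theorem \ref{thm:sing}(2). The first uses a discrepancy computation similar to Scala's for $X_m$ \cite{Sca}.

\begin{proposition}
If $R$ is singular and not of type ADE, then $F_R$ does not have rational singularities.
\end{proposition}
\begin{proof}
The ideal $I_m$ is trivial where $q$ is prime to $c$, and also where the roots of $q$ have $m$ distinct images. So its zero set has codimension at least two in the affine space $D_m$. A nowhere vanishing section of $\omega_{Y_m}(1)$ must therefore be a constant multiple of the volume form $\Omega$ of $D_m$. Thus $\omega_{Y_m}$ is locally generated by $\Omega/\bar\alpha$, where $\bar\alpha$ generates $I_m\cO_{Y_m}$.

If $Y_m^\circ$ has rational singularities, these forms are regular on every resolution. Then
\begin{equation}\label{eq:disc}
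\mathrm{ld}(w)>w(I_m)
\end{equation}
for every divisorial valuation $w$ centered on $D_m^\circ$, where $\mathrm{ld}$ is the log discrepancy over $D_m^\circ$. We find a valuation that violates this.

Choose $l_j\leq\mu_j$ with sum $m$. Near $q_0$, give weight $1/\mu_j$ to each of the $l_j$ variables $s_i-p_j$ belonging to $p_j$. This defines a monomial valuation $w$ in the elementary symmetric functions of these groups of variables, which are local coordinates on $D_m$. Its log discrepancy is the sum of the weights of the coordinates. Hence
$$\mathrm{ld}(w)+w(\Delta)=\sum_j\frac1{\mu_j}\left[\binom{l_j+1}2+\binom{l_j}2\right]=\sum_j\frac{l_j^2}{\mu_j}\leq m.$$
So \eqref{eq:disc} fails as soon as every alternating polynomial has valuation at least $m$. In any local coordinates at $p$, an alternating polynomial expands in determinants formed from $m$ distinct monomials.

If $R$ has multiplicity at least four, take $m=4$. Both $x$ and $y$ have weight at least one, so every such determinant has weight at least $0+1+1+2=4$.

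Otherwise $R$ is a triple point whose strict transform has a triple point. If $y=0$ is the common tangent of the branches, then $y$ has weight at least two. Take $m=3$. Every determinant has weight at least $0+1+2=3$.
\end{proof}

\begin{proposition}
If $R$ is of type ADE, then $F_R$ has rational singularities.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:normal}, $F=F_R$ is normal. Let $\tau:\widehat F\to F$ be a resolution. There is an exact sequence
$$0\to\tau_*\omega_{\widehat F}\to\cO_F(-2)\to\cO_{\cN}(-2)\to0,$$
where $\cN$ is a subscheme supported exactly on the non-rational locus. This locus is $V^\times$-stable and has codimension at least two.

\emph{Step 1: a global criterion.}
Suppose all points of $\cN$ are modules over a planar ring $R'$, with $R\subseteq R'\subseteq\tR$, whose local factors have multiplicity at most two. We claim that $\cN$ is empty.

Assume it is not, and let $d=\dim\cN$. By Grauert--Riemenschneider vanishing and the rationality of $\widehat F$, the sheaf $\tau_*\omega_{\widehat F}$ has no cohomology below degree $\delta$. The same holds for $\cO_F(-2)$ by Theorem \ref{thm:gor}. Since $d\leq\delta-2$, we get $H^d(\cN,\cO(-2))=0$. Top cohomology is right exact, so $H^d(\cN',\cO(-2))=0$ for every reduced component $\cN'$ of dimension $d$.

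On the other hand, every fractional ideal of $R'$ is principal over one of the finitely many rings $R''$ between $R'$ and $\tR$, and these rings are again planar \cite{Bass}. So $\cN$ consists of finitely many $V^\times$-orbits, and $\cN'$ is a translate of some $F_{R''}$. By Theorem \ref{thm:gor}, $\cO(-2)$ is the dualizing sheaf of $\cN'$. Its top cohomology is nonzero, a contradiction.

Taking $R'=R$ proves the proposition for double points. From now on, let $(R,\fm)$ be a triple point and let $R'$ be its blow-up. It suffices to show that $F$ has rational singularities at every point $M$ that is not an $R'$-module.

\emph{Step 2: reduction to a curvilinear subscheme.}
In general coordinates, $R'$ has basis $1,y/x,y^2/x^2$ over $\C[[x]]$. Hence $\fm^2R'=x^2R'\subseteq R$. Put $M^\vee=\{v\in E\mid vM\subseteq R\}$, which is contained in $\tR$. If $M^\vee M\subseteq\fm^2$, then $R'M\subseteq M^{\vee\vee}=M$, contrary to our assumption.

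So there is a nonzerodivisor $v\in M^\vee$ with $vM\not\subseteq\fm^2$. After translating $M$ by a unit, we may assume $v=q_0=\prod_j(s-p_j)^{l_j}$. By Lemmas \ref{lem:bundle} and \ref{lem:smooth}, the pair $(q_0,M)$ gives a point $(\xi_0,q_0)\in Y_m^\circ$.

For a point $(\xi,q)\in Y_m^\circ$ with image $M'\in F$, let $\widetilde M'$ be the preimage of $M'$ in $\C[\tC]$. The elements of $q\widetilde M'$ are regular functions on $\nu(\tC)$. They vanish on $\xi$ for general $q$, and hence for all $q$. Therefore the ideal of $\xi_0$ contains $q_0M$, and $\xi_0$ is curvilinear.

\emph{Step 3: the local equations.}
Choose a smooth germ $\Gamma$ that contains $\xi_0$ and is not a branch of the curve. Lemma \ref{lem:chart} applies in any coordinates in which $\Gamma$ is a graph over the $x$-axis, with $h_0$ a sufficiently long Taylor polynomial. We must show that $\cD$ has rational singularities.

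The germ $\cD$ is the fiber product over $H_N$ of germs $\cD_j$, one for each branch. Here $\cD_j$ parametrizes factorizations of the Weierstrass polynomial of $y-h(x)$ at $p_j$ into monic factors of degrees $l_j$ and $o_j-l_j$. In particular, replacing $l_j$ by $o_j-l_j$ does not change it.

If $l_j\in\{0,o_j\}$ for some $j$, then $\cD_j=H_N$ and that branch can be dropped. What remains is either smooth or a local model for a double point, so Step 1 applies. We may thus assume $0<l_j<o_j$ for all $j$. Then every smooth branch is tangent to $\Gamma$, which rules out three branches.

Suppose there are two branches. Take the smooth one to be $y=0$, so that $h_0$ is divisible by $x^2$. The germ $\cD_1$ parametrizes factorizations $h=f_1f_2$ with $f_1$ monic of degree $l_1$. It is smooth, with the coefficients of $f_1$ and $f_2$ as coordinates. On the other branch, $y(s)$ has order $o_2\in\{2,3\}$, so we may take $l_2=1$. Then $\cD$ is the hypersurface
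$$y(s)=f_1(x(s))\,f_2(x(s)).$$
The two factors on the right can replace the constant terms of $f_1$ and $f_2$ as coordinates. So $\cD$ is the product of a smooth germ and a surface singularity of type $A_{o_2-1}$.

Finally, suppose the curve is $(s^3,s^b)$ with $b\in\{4,5\}$. If $\min(l_1,o_1-l_1)=1$, then $\cD$ is smooth, since its single equation can be solved for the constant term of $h$. Otherwise $\Gamma$ is tangent to $y=0$, we have $o_1=b$, and we may take $l_1=2$. After eliminating the constant term of $h$, the remaining equation is
$$\frac{s_1^b-s_2^b}{s_1-s_2}=u_1u_2,\qquad u_1=\frac{s_1^3-s_2^3}{s_1-s_2},\qquad u_2=\frac{h(s_1^3)-h(s_2^3)}{s_1^3-s_2^3}.$$
The functions $s_1+s_2$, $u_1$ and $u_2$ are part of a coordinate system. Modulo $u_1$, the left-hand side is $-(s_1+s_2)^{b-1}$. So $\cD$ is the product of a smooth germ and a surface singularity of type $A_{b-2}$. All of these singularities are rational.
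\end{proof}

\section{Unramified fibers and compactified Jacobians}\label{sec:app}
\subsection{Unramified affine Springer fibers}
\begin{proof}[Proof of Theorem \ref{thm:unram}]
The branches $y=\gamma_i(t)$ are smooth, so $F$ is normal by Theorem \ref{thm:sing}.

For the character formula, we may take $F=F_R$ with the linearization $\det(V/M)$. Here $\tR=\cO^n$, and $T$ acts through the constants in $\tR^\times$. Consider the family in the proof of Theorem \ref{thm:hilb}. After a further \'etale base change, the idempotents of $V$ lift to $e\cV$. Then $T$ acts on the family, and the character of $H^0(\cO(k))$ is constant.

In the general fiber, the deformed $i$th and $j$th branches meet in $d_{ij}$ nodes, by conservation of intersection numbers. These are all $\delta$ nodes. Each contributes the $k$th symmetric power of a two-dimensional space with weights $x_i$ and $x_j$. This gives the formula.

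Now let $\gamma=tz$, so that $\delta=\binom n2$. Embed the flag variety in $\Gr_n$ by
$$U_\bullet\longmapsto U_1\oplus tU_2\oplus\cdots\oplus t^{n-2}U_{n-1}\oplus t^{n-1}\cO^n.$$
The determinant bundle restricts to $\bigotimes_i\det(\C^n/U_i)$. By the Weyl dimension formula, the Hilbert polynomial is $(k+1)^\delta$.

These lattices are stable under $t\partial_t$. Their translates by $\exp(tz/\epsilon)$ are therefore stable under $\epsilon t\partial_t-tz$. Let $X$ be the flat limit of the translated flag varieties as $\epsilon\to0$. Then $X$ has dimension $\delta$ and is supported on $\Sp_{tz}$, so it contains a component $F$. By Theorem \ref{thm:main}, $F$ and $X$ have the same Hilbert polynomial. Hence $X=F$ as schemes.
\end{proof}

Degenerations of flag varieties of this kind also appear in the local models of \cite{LLLM}.

\begin{example}
Let $\gamma=t^dz$ with $d\geq1$, as in \cite{Kiv}. The components are normal and Gorenstein for all $n$ and $d$. By Theorem \ref{thm:sing}, they have rational singularities exactly when $n\leq2$ or $(n,d)=(3,1)$.
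\end{example}

\subsection{Compactified Jacobians}\label{sec:jac}
\begin{proof}[Proof of Corollary \ref{cor:jac}]
Let $\nu:C'\to C$ be the normalization of the curve, and let $R$ be the product of its completed singular local rings. Consider pairs $(\cL,\cM)$ with $\cL\in\Jac(C')$ and $\fc\,\nu_*\cL\subseteq\cM\subseteq\nu_*\cL$. Require that $\cM$ defines a point of $F_R$ under a trivialization of $\cL/\fc\cL$. This does not depend on the trivialization, since $F_R$ is $V^\times$-stable.

Such pairs form a locally trivial bundle over $\Jac(C')$ with fiber $F_R$. Its total space is a projective variety, and it is Gorenstein by Theorem \ref{thm:gor}. The map $(\cL,\cM)\mapsto\cM$ sends it to the compactified Jacobian, which is irreducible \cite{AIK,Rego}.

Given $\cM$, the bundle $\cL$ is obtained from $\nu^*\cM/\text{torsion}$ by adding an effective divisor of degree at most $\delta$ supported over the singular points. There are finitely many choices, so the map is finite. If $\cM$ is invertible, then $\cL=\nu^*\cM$, so the map is birational. When all branches are smooth, the source is normal by Proposition \ref{prop:normal}.
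\end{proof}

\subsection{Other root data}
Our arguments use spectral curves and the Hilbert scheme of the plane, so they are confined to type A. We do not know whether Theorem \ref{thm:main} holds for the other simply-laced groups, with $\cO(1)$ the line bundle of level one.

\end{document}
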